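# Support varieties of simple modules for simple algebraic groups in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected algebraic group in characteristic $p>0$. We determine the support variety, over the first Frobenius kernel, of every simple $G$-module, for every $p$. The answer for general highest weights was previously known only when $p$ is at least the Coxeter number and Lusztig's character formula holds. Outside the special characteristics we also determine the support varieties of all line bundle cohomology groups $H^i(\lambda)$. The proof uses the Casimir element to deform the support variety into a family, and detects a semisimple orbit in this family from a single highest weight space.

## 1. Introduction

### 1.1. The problem

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $G$ be a simple, simply connected group over $k$, with Lie algebra $\mathfrak g$ and maximal torus $T$. We write $X$ for the weight lattice, $X^+$ for the dominant weights, $\Phi$ for the roots, $Q=\mathbb Z\Phi$ for the root lattice, and $W$ for the Weyl group. The Coxeter number is $h$, the half sum of the positive roots is $\rho$, and $w\cdot\lambda=w(\lambda+\rho)-\rho$.

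As in [J2], $B$ is the negative Borel subgroup, $H^i(\lambda)=H^i(G/B,\mathcal L(\lambda))$, and $L(\lambda)$ is the simple module of highest weight $\lambda$. Modules for algebraic groups are finite-dimensional.

The *support variety* of a $G$-module $M$ is
$$V(M)=\{e\in\mathfrak g\smallsetminus\{0\} : e^{[p]}=0,\ M\text{ is not free over }k[e]/(e^p)\}\cup\{0\}.$$
It is homeomorphic to the cohomological support of $M$ over the Frobenius kernel $G_1$, and its dimension is the complexity of $M$ [FP, SFB]. The problem is to determine $V(L(\lambda))$.

### 1.2. Previous results

For $\lambda\in X$ put
$$\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda+\rho,\alpha^\vee\rangle\in p\mathbb Z\}.$$
The supports of induced modules are known. The following theorem is due to Jantzen in type $A$ [J1], to Nakano, Parshall and Vella for good $p$ [NPV, Theorem 6.2.1], and to the University of Georgia VIGRE Algebra Group for bad $p$ [UGA].

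**Theorem 1.1 (known).** *For $\lambda\in X^+$, the variety $V(H^0(\lambda))$ is irreducible of dimension $|\Phi|-|\Phi_\lambda|$, and it depends only on the set $W\cdot\lambda+pX$. If $p$ is good, then $\Phi_\lambda$ is $W$-conjugate to the subsystem $\Phi_J$ spanned by a set $J$ of simple roots, and $V(H^0(\lambda))=G\cdot\mathfrak u_J$. Here $\mathfrak u_J$ is the Lie algebra of the unipotent radical of the corresponding parabolic subgroup.*

For any $\lambda\in X$, let $\mathcal V_\lambda$ denote the common support of the modules $H^0(\mu)$ with $\mu\in X^+\cap(W\cdot\lambda+pX)$.

For simple modules and for higher cohomology, the following was known.

- The inclusion $V(L(\lambda))\subseteq\mathcal V_\lambda$ follows from the linkage principle [NPV, 7.4.1]. The difficulty is the lower bound.
- The paper [NPV] treats groups of rank two in good characteristic. It also treats regular weights, with a result attributed to Jantzen. For $p>h$ the regular case also follows from [Gr] and [BFRSW, §5.2].
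- Drupieski, Nakano and Parshall [DNP] proved $V(L(\lambda))=\mathcal V_\lambda$ for all $\lambda$, assuming that $p\ge h$ **and that Lusztig's character formula holds for all restricted weights**. Williamson [Wi] later showed that no lower bound on $p$ that is polynomial in $h$ guarantees this formula.
- Hardesty [Ha] determined the supports of the nonzero $H^i(\lambda)$ for $SL_3$, and left general groups as a conjecture.

### 1.3. New results

Normalise the $W$-invariant inner product so that short roots satisfy $(\alpha,\alpha)=2$. In simply laced types all roots count as short. Put $d_\alpha=(\alpha,\alpha)/2$.

Call $p$ *special* if it divides some $d_\alpha$. This means $p=2$ in types $B_n$, $C_n$ ($n\geq2$) and $F_4$, or $p=3$ in type $G_2$. Good primes are never special.

**Theorem A.** *Suppose that $p$ is not special. Then*
$$V(L(\lambda))=\mathcal V_\lambda=V(H^0(\lambda))\qquad\text{for all }\lambda\in X^+.$$
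*In particular, $L(\lambda)$ has complexity $|\Phi|-|\Phi_\lambda|$. More generally, for all $\lambda\in X$ and $i\ge0$, every nonzero subquotient $M$ of $H^i(\lambda)$ satisfies $V(M)=\mathcal V_\lambda$.*

Now let $p$ be special. By Steinberg's tensor product theorem, $V(L(\lambda+p\mu))=V(L(\lambda))$ for $\lambda$ restricted and $\mu$ dominant. So it suffices to treat restricted $\lambda$.

Write $\lambda=\lambda_s+\lambda_l$, where $\lambda_s$ involves only the fundamental weights of short simple roots, and $\lambda_l$ only those of long simple roots. Let $\tau:G\to G'$ be the special isogeny onto the simply connected group with the dual root system. Then $\lambda_l=\tau^*\lambda'$, where $\lambda'$ is the restricted weight of $G'$ with the same coefficients as $\lambda_l$. Write $\mathcal V'_{\lambda'}$ for the variety of Theorem 1.1 for $G'$.

**Theorem B.** *Suppose that $p$ is special and $\lambda$ is restricted. Then*
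$$V(L(\lambda))=\mathcal V_{\lambda_s}\cap(d\tau)^{-1}(\mathcal V'_{\lambda'}).$$

Together, Theorems A and B determine $V(L(\lambda))$ for every $G$, $p$ and $\lambda$. The results of [UGA] are needed only for bad $p$.

### 1.4. The method and an analogy

Baine, Fell, Romanov, Sherman and Williamson [BFRSW] study the functor that restricts a $G$-module to $k[e]/(e^p)$ and discards the free summands. It is nonzero on $M$ exactly when $e\in V(M)$. Their insight is that, for regular $e$, this functor behaves like a cohomology theory. They conjecture that it is the hypercohomology of a perverse sheaf on the affine Grassmannian.

From this point of view, the generic dimensions used in [NPV, DNP, Ha] are Euler characteristics. One needs character formulas to exclude cancellation in them. But hypercohomology can be shown to be nonzero without computing an Euler characteristic: one deforms it to torus-equivariant cohomology and localises at the fixed points.

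Our proof resembles this argument, but is algebraic and treats all $e$ at once. The Casimir element supplies the deformation (§3), and a highest weight space plays the role of a fixed point (§4). The proofs do not depend on the conjecture of [BFRSW].

To define the deformation we describe supports by projective dimension over hypersurfaces. This description is due to Avramov and Avramov–Buchweitz [Av, AB], and was developed for Hopf algebras by Negron and Pevtsova [NP]. Our hypersurfaces involve the Casimir element as well as the $p$-centre. We return to nilpotent elements using the asymptotic cones of Borho and Kraft [BK].

## 2. An integral Casimir element

To obtain a useful Casimir element in all characteristics, we enlarge the centre of $G$. Put
$$\tilde X=\{(\mu,\mu')\in X\oplus X:\mu-\mu'\in Q\},\qquad \tilde Y=\operatorname{Hom}(\tilde X,\mathbb Z).$$
Identify a root $\alpha$ with $(\alpha,0)$, and its coroot with $(\mu,\mu')\mapsto\langle\mu,\alpha^\vee\rangle$. This is the root datum of the reductive group $\tilde G=(G\times T)/Z$, where the scheme-theoretic centre $Z$ of $G$ is embedded antidiagonally. Its derived group is $G$.

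For $\mu\in X$ write $\tilde\mu=(\mu,\mu)$. Then
$$\tilde X=Q\oplus\{\tilde\mu:\mu\in X\}.\tag{2.1}$$

Let $\tilde{\mathfrak g}=\operatorname{Lie}\tilde G$, with Cartan subalgebra $\mathfrak t=\tilde Y\otimes k$. Choose Chevalley root vectors $e_\alpha$ with $[e_\alpha,e_{-\alpha}]=\alpha^\vee$. Let $U=U(\tilde{\mathfrak g})$ be the ordinary enveloping algebra. We use the same letter for a weight and its image in $\mathfrak t^*=\tilde X\otimes k$.

Since $\tilde G/G$ is a torus, every $e\in\tilde{\mathfrak g}$ with $e^{[p]}=0$ lies in $\mathfrak g$. So the support of a $\tilde G$-module is the same whether it is computed in $\mathfrak g$ or in $\tilde{\mathfrak g}$.

Define a quadratic form on $\tilde X$ by
$$q(\mu,\mu')=\tfrac12(\mu,\mu)-\tfrac12(\mu',\mu'),$$
where the brackets on the right denote the inner product. If $\gamma=\mu-\mu'\in Q$, this equals $(\mu',\gamma)+\frac12(\gamma,\gamma)$, which is an integer. Let $b(\eta,\zeta)=q(\eta+\zeta)-q(\eta)-q(\zeta)$. For $\alpha\in\Phi$ we have
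$$q(\alpha)=d_\alpha,\qquad b(\eta,\alpha)=d_\alpha\langle\eta,\alpha^\vee\rangle.\tag{2.2}$$

The function $\phi(\eta)=q(\eta)+b(\eta,\tilde\rho)$ is a polynomial with integer coefficients in any basis of $\tilde X$. Thus $\phi\in\operatorname{Sym}(\tilde Y)$, and we may define over $\mathbb Z$
$$\Omega=\phi+\sum_{\alpha>0}d_\alpha\,e_{-\alpha}e_\alpha .\tag{2.3}$$

Over $\mathbb C$, the element $2\Omega$ is the usual Casimir element of the derived algebra plus a polynomial in the centre of the Lie algebra. It is therefore invariant under the adjoint action. The integral enveloping algebra and the coordinate ring of the split $\mathbb Z$-form of $\tilde G$ are torsion-free. Hence invariance holds over $\mathbb Z$, and so over $k$. Thus $\Omega\in U$ is $\tilde G$-invariant and central.

For $\eta\in\tilde X$, let $x_\eta\in\mathfrak t$ be the image of $b(\eta+\tilde\rho,-)\in\tilde Y$. Then
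$$x_\eta^{[p]}=x_\eta,\qquad \alpha(x_\eta)=d_\alpha\langle\eta+\tilde\rho,\alpha^\vee\rangle\ \text{ in }k.\tag{2.4}$$

**Lemma 2.1.** *Every subquotient of $H^i(\lambda)$ extends to a $\tilde G$-module on which $\Omega$ acts by a scalar.*

*Proof.* The groups $G$ and $\tilde G$ have the same flag variety, and the $\tilde G$-module $H^i(\tilde\lambda)$ restricts to $H^i(\lambda)$. The central torus acts on it by a character, so every $G$-submodule is a $\tilde G$-submodule. It therefore suffices to show that $\Omega$ acts by a scalar on the sheaf $\mathcal L(\tilde\lambda)$.

Local sections are functions on open subsets of $\tilde G$ that transform by a fixed character under right translation by the Borel subgroup. The algebra $U$ acts on them by differentiating left translations. Since $\Omega$ is invariant under conjugation, its action equals the action of its antipode by right translations. That antipode has weight zero, so it lies in $U(\mathfrak t)+\sum_{\alpha>0}Ue_{-\alpha}$. It therefore acts by the same scalar on all local sections. ∎

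## 3. The deformed support

In §§3 and 4, $p$ is arbitrary, and $M$ is a nonzero $\tilde G$-module on which $\Omega$ acts by a scalar $c$.

For $y\in\tilde{\mathfrak g}$ put $\xi(y)=y^p-y^{[p]}\in U$. These elements are central and annihilate $M$. The map $\xi$ is additive and $\tilde G$-equivariant, and $\xi(sy)=s^p\xi(y)$ for $s\in k$.

Let $E=\tilde{\mathfrak g}\oplus k$, with $\tilde G$ acting trivially on the second summand. For $a=(y,t)\in E$ define
$$f_a=\xi(y)+t^p(\Omega-c),\qquad A_a=U/(f_a).$$
Then $f_a$ is central and $M$ is an $A_a$-module.

If $a\neq0$, then $f_a\ne0$. To see this, write $y=\sum y_iv_i$ in a basis consisting of root vectors and a basis of $\mathfrak t$. Then $\xi(y)=\sum y_i^p(v_i^p-v_i^{[p]})$. For a short positive root $\alpha$, the Poincaré–Birkhoff–Witt (PBW) monomial $e_{-\alpha}e_\alpha$ has coefficient $t^p$ in $f_a$. If $t=0$, the monomial $v_i^p$ has coefficient $y_i^p$.

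Writing $\operatorname{pd}$ for projective dimension, define the *deformed support*
$$\mathcal S(M)=\{a\in E\smallsetminus\{0\}:\operatorname{pd}_{A_a}M=\infty\}\cup\{0\}.$$

**Proposition 3.1.** *The set $\mathcal S(M)$ is a closed, $\tilde G$-stable cone in $E$.*

*Proof.* It is a cone because $f_{sa}=s^pf_a$. An element $g\in\tilde G$ induces an isomorphism $A_a\to A_{ga}$. The pullback of $M$ along this isomorphism is isomorphic to $M$, via the action of $g$. This proves stability. We prove closedness in two steps.

*Step 1: a test module.* Let $I$ be the ideal of $U$ generated by all the $f_a$. Then $U/I$ is a quotient of the restricted enveloping algebra, so it is finite-dimensional. Let $N$ be the direct sum of its simple modules, one from each isomorphism class. We claim that, for $a\neq0$,
$$a\in\mathcal S(M)\iff \operatorname{Ext}^n_{A_a}(M,N)\ne0\ \text{ for all }n\ge1.\tag{3.1}$$

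The algebra $A_a$ is a finite module over a finitely generated central subalgebra. Over such an algebra, a finitely generated module has projective dimension less than $n$ if and only if its $\operatorname{Ext}^n$ into every simple module vanishes. This standard fact follows by completing at the maximal ideals of the central subalgebra and taking minimal projective resolutions.

If a simple $A_a$-module $L$ is not killed by $I$, then some central element $f_{a'}$ acts invertibly on $L$ and by zero on $M$. Hence $\operatorname{Ext}^*_{A_a}(M,L)=0$. The remaining simple modules are the summands of $N$. This proves (3.1).

*Step 2: semicontinuity.* Let $R=k[E]=k[y_i,t]$, and let $k_a$ be its residue field at $a$. Put
$$F=\sum_i y_i^p\otimes\xi(v_i)+t^p\otimes(\Omega-c),\qquad \mathcal A=(R\otimes U)/(F).$$
The ring $R\otimes U$ is a Noetherian domain. So
$$0\to R\otimes U\xrightarrow{\,F\,}R\otimes U\to\mathcal A\to0$$
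is a resolution of $\mathcal A$ by free $R$-modules. For $a\ne0$, multiplication by $f_a$ is injective on $U$. Hence $\operatorname{Tor}^R_j(k_a,\mathcal A)=0$ for $j>0$, and $k_a\otimes_R\mathcal A=A_a$.

Choose a resolution $P_\bullet\to R\otimes M$ by finitely generated free $\mathcal A$-modules. For $a\neq0$, its terms are acyclic for $k_a\otimes_R-$. Therefore $k_a\otimes_RP_\bullet$ computes $\operatorname{Tor}^R_*(k_a,R\otimes M)$, and so it is a free resolution of $M$ over $A_a$.

Consequently $C^\bullet=\operatorname{Hom}_{\mathcal A}(P_\bullet,R\otimes N)$ is a complex of free $R$-modules of finite rank with
$$H^n(k_a\otimes_RC^\bullet)=\operatorname{Ext}^n_{A_a}(M,N)\qquad(a\ne0).$$
The dimension of the left side is upper semicontinuous in $a$. By (3.1), the set $\mathcal S(M)\smallsetminus\{0\}$ is an intersection of closed subsets of $E\smallsetminus\{0\}$. Hence $\mathcal S(M)$ is closed. ∎

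The fibre at $t=0$ is the ordinary support.

**Proposition 3.2.** *For $y\in\tilde{\mathfrak g}$, we have $(y,0)\in\mathcal S(M)$ if and only if $y\in V(M)$.*

*Proof.* Assume $y\ne0$. Let $\mathfrak a$ be the abelian restricted subalgebra spanned by $y,y^{[p]},y^{[p]^2},\dots$. Put
$$D=U(\mathfrak a)/(\xi(y)),\qquad A=U/(\xi(y)).$$
By PBW, $A$ is free as a left and as a right $D$-module.

Suppose $y\in V(M)$. Then $D=k[y]/(y^p)$ and $M$ is not free over $D$, so $\operatorname{pd}_DM=\infty$. Projective $A$-modules restrict to projective $D$-modules. Hence $\operatorname{pd}_AM=\infty$.

Suppose $y\notin V(M)$. We claim that $\operatorname{pd}_D(K\otimes M)<\infty$ for every finite-dimensional restricted $\mathfrak a$-module $K$. There are two cases.

- If $y^{[p]}=0$, then $M$ is free over the Hopf algebra $D=k[y]/(y^p)$. Hence $K\otimes M$ is free.
- If $y^{[p]}\ne0$, then $\xi(y)$ is a polynomial on $\mathfrak a^*$ whose differential is the nonzero constant $-y^{[p]}$. So $D$ is a smooth commutative algebra and has finite global dimension.

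Now consider the relative Chevalley–Eilenberg complex, with terms $U\otimes_{U(\mathfrak a)}\Lambda^j(\tilde{\mathfrak g}/\mathfrak a)$. It is a finite resolution of the trivial module in every characteristic, because its associated graded complex for the PBW filtration is the Koszul complex of $\tilde{\mathfrak g}/\mathfrak a$.

Tensor this resolution with $M$ and apply the tensor identity. We obtain a finite resolution of $M$ with terms
$$U\otimes_{U(\mathfrak a)}\bigl(\Lambda^j(\tilde{\mathfrak g}/\mathfrak a)\otimes M\bigr)=A\otimes_D\bigl(\Lambda^j(\tilde{\mathfrak g}/\mathfrak a)\otimes M\bigr).$$
The functor $A\otimes_D-$ is exact and preserves projectives. By the claim, each term has finite projective dimension over $A$. Hence so does $M$. ∎

For $y\in\tilde{\mathfrak g}$, let $C_y$ be the closure in $E$ of $\{(s\operatorname{Ad}(g)y,\,s):g\in\tilde G,\ s\in k^\times\}$. The *asymptotic cone* of the orbit of $y$ is
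$$\operatorname{As}(y)=\{e\in\tilde{\mathfrak g}:(e,0)\in C_y\}.$$

**Corollary 3.3.** *If $(y,1)\in\mathcal S(M)$, then $\operatorname{As}(y)\subseteq V(M)$, and*
$$\dim V(M)\ \ge\ \dim\operatorname{As}(y)\ =\ \dim\tilde G\cdot y\ \ge\ \dim[\tilde{\mathfrak g},y].$$

*Proof.* Proposition 3.1 gives $C_y\subseteq\mathcal S(M)$, and Proposition 3.2 then gives the inclusion.

The variety $C_y$ is irreducible of dimension $\dim\tilde G\cdot y+1$. The function $t$ vanishes at $0\in C_y$ but is not identically zero on $C_y$. By Krull's principal ideal theorem, its zero set has dimension $\dim\tilde G\cdot y$. Finally, $[\tilde{\mathfrak g},y]$ lies in the tangent space at $y$ of the smooth variety $\tilde G\cdot y$. ∎

## 4. Localisation at a highest weight

We now produce points of $\mathcal S(M)$ with $t=1$. Part (b) below is needed only for special $p$.

**Proposition 4.1.** *Let $\eta\in\tilde X$ be a weight of $M$ that is maximal for the dominance order, and let $x=x_\eta$.*

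*(a) We have $(x,1)\in\mathcal S(M)$.*

*(b) Suppose that all weights of $M$ are $\le\eta$. Let $\beta$ be a simple root with $p\mid d_\beta$ and $\langle\eta,\beta^\vee\rangle=0$. Then $(x+e_\beta,1)\in\mathcal S(M)$.*

*Proof.* We treat both parts together. In case (a) put $J=\varnothing$ and $y=x$. In case (b) put $J=\{\beta\}$ and $y=x+e_\beta$. Write
$$\tilde{\mathfrak g}=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+,$$
where $\mathfrak l\supseteq\mathfrak t$ is the Levi subalgebra of $J$, and $\mathfrak n^\pm$ is spanned by the $e_{\pm\alpha}$ with $\alpha>0$ and $\alpha\notin J$. Put $f=f_{(y,1)}$ and $A=U/(f)$.

*Step 1: the projection of $f$ to the Levi subalgebra.* The positive root vectors kill $M_\eta$, so (2.3) gives $c=\phi(\eta)$. Define
$$\psi=x^p-x+\phi-\phi(\eta)\in U(\mathfrak t)=k[\mathfrak t^*].$$
Put $\bar f=\psi$ in case (a), and $\bar f=\psi+e_\beta^p$ in case (b). Then $\bar f\in U(\mathfrak l)$. Using $d_\beta=0$ in $k$ in case (b), we have
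$$f-\bar f\in\mathfrak n^-U.\tag{4.1}$$

For $\zeta\in\mathfrak t^*$, the definition of $x$ gives $\phi(\eta+\zeta)-\phi(\eta)=\zeta(x)+q(\zeta)$. Since $\eta(x)\in\mathbb F_p$, we also have $(x^p-x)(\eta+\zeta)=\zeta(x)^p-\zeta(x)$. The linear terms cancel, and we obtain the key identity
$$\psi(\eta+\zeta)=\zeta(x)^p+q(\zeta).\tag{4.2}$$
Thus $\psi$ vanishes to order at least two at $\eta$.

We check that $\psi\neq0$. Let $\alpha$ be a short simple root. If $p>2$, the quadratic part of (4.2) is $q$, and $q(\alpha)=1$. If $p=2$, then (4.2) is a quadratic form with polar form $b$, and $b(\tilde\rho,\alpha)=1$. So $\psi\ne0$, and $\bar f\neq0$ by PBW.

*Step 2: the $\mathfrak n^-$-homology of $A$.* Grade $U$ and $M$ by the group $\Gamma=\tilde X/\mathbb ZJ$, using their weight decompositions. The subalgebra $U(\mathfrak l)$ and the element $f$ have degree zero. In particular $A$ is graded.

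By PBW, $H_j(\mathfrak n^-,U)=0$ for $j>0$, and
$$H_0(\mathfrak n^-,U)=U/\mathfrak n^-U\cong U(\mathfrak l)\otimes U(\mathfrak n^+)$$
as a graded left $U(\mathfrak l)$-module. For $u\in U$, (4.1) gives $uf=fu\equiv\bar fu$ modulo $\mathfrak n^-U$. So multiplication by $f$ on $U/\mathfrak n^-U$ is left multiplication by $\bar f$.

This map is $U(\mathfrak l)$-linear, so $\bar f$ is central in $U(\mathfrak l)$. It is also injective, because $\bar f\ne0$ and $U(\mathfrak l)$ is a domain.

Put $\bar A=U(\mathfrak l)/(\bar f)$. The long exact sequence of $0\to U\xrightarrow{f}U\to A\to0$ gives
$$H_j(\mathfrak n^-,A)=0\quad(j>0),\qquad H_0(\mathfrak n^-,A)\cong\bar A\otimes U(\mathfrak n^+).\tag{4.3}$$
In particular, each graded component of $H_0(\mathfrak n^-,A)$ is a free $\bar A$-module.

*Step 3: the $\mathfrak n^-$-homology of $M$ in the degree of $\eta$.* Let $[\eta]$ be the class of $\eta$ in $\Gamma$. The component of $M$ of degree $[\eta]$ is $M_\eta$. This is clear in case (a). In case (b), the reflection $s_\beta$ exchanges $\eta-n\beta$ and $\eta+n\beta$, so neither is a weight of $M$ when $n>0$.

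For $j>0$, the space $\Lambda^j\mathfrak n^-\otimes M$ is zero in degree $[\eta]$. In case (a) this follows from the maximality of $\eta$. In case (b) it holds because all weights of $M$ are $\le\eta$, and every root of $\mathfrak n^+$ involves a simple root other than $\beta$. The Chevalley–Eilenberg complex therefore gives
$$H_j(\mathfrak n^-,M)_{[\eta]}=0\quad(j>0),\qquad H_0(\mathfrak n^-,M)_{[\eta]}=M_\eta.\tag{4.4}$$

*Step 4: descent of finite projective dimension.* Suppose, for a contradiction, that $\operatorname{pd}_AM<\infty$. Truncating a graded free resolution gives a finite graded resolution $P_\bullet\to M$ by projective modules. Each $P_j$ is a graded direct summand of a graded free $A$-module.

By (4.3), the complex $(P_\bullet/\mathfrak n^-P_\bullet)_{[\eta]}$ consists of projective $\bar A$-modules and computes $H_*(\mathfrak n^-,M)_{[\eta]}$. By (4.4), it is a finite projective resolution of $M_\eta$. Thus
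$$\operatorname{pd}_{\bar A}M_\eta<\infty.\tag{4.5}$$

*Step 5: the contradiction.* In case (a) put $\mathfrak a=\mathfrak t$. In case (b) put $\mathfrak a=\mathfrak t'\oplus ke_\beta$, where $\mathfrak t'=\ker\beta\subseteq\mathfrak t$. In both cases $\mathfrak a$ is an abelian subalgebra of $\mathfrak l$.

We have $\bar f\in U(\mathfrak a)=k[\mathfrak a^*]$. This is clear in case (a). In case (b), equations (2.2) and (2.4) give $\beta(x)=0$ and $q(\zeta+s\beta)=q(\zeta)$ for all $s\in k$. By (4.2), $\psi$ is then a polynomial on $\mathfrak t^*/k\beta$, that is, $\psi\in U(\mathfrak t')$.

The algebra $\mathfrak a$ acts on $M_\eta$ by a character. This character is $\eta$ on $\mathfrak a\cap\mathfrak t$, and in case (b) it is zero on $e_\beta$. Let $\mathfrak m\subset k[\mathfrak a^*]$ be its maximal ideal. Step 1 shows that $0\ne\bar f\in\mathfrak m^2$. Hence the commutative ring $D=k[\mathfrak a^*]/(\bar f)$ is not regular at $\mathfrak m$.

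On the other hand, $\bar A$ is free over $D$ by PBW, so (4.5) gives $\operatorname{pd}_DM_\eta<\infty$. The module $M_\eta$ is a nonzero direct sum of copies of the residue field at $\mathfrak m$. By the Auslander–Buchsbaum–Serre theorem, $D$ is regular at $\mathfrak m$. This is a contradiction. ∎

## 5. Proof of Theorem A

We first recall the known upper bound, which holds for every $p$.

**Lemma 5.1.** *If the highest weights of all composition factors of a $G$-module $M$ lie in $W\cdot\lambda+pX$, then $V(M)\subseteq\mathcal V_\lambda$.*

*Proof.* Let $e\notin\mathcal V_\lambda$ satisfy $e^{[p]}=0$. The algebra $k[e]/(e^p)$ is local and self-injective. So if two terms of a short exact sequence are free over it, the third is free too.

Let $\mu\in W\cdot\lambda+pX$ be dominant. Then $H^0(\mu)$ is free over $k[e]/(e^p)$ by Theorem 1.1. By the strong linkage principle [J2, II.6.13], the composition factors of $H^0(\mu)/L(\mu)$ have highest weights $\mu'<\mu$ in $W\cdot\lambda+pX$. By induction, $L(\mu)$ is free. Hence $M$ is free. ∎

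*Proof of Theorem A.* Let $M$ be a nonzero subquotient of $H^i(\lambda)$. This includes the case $L(\lambda)\subseteq H^0(\lambda)$. By [J2, II.6.13], the highest weights of the composition factors of $M$ lie in $W\cdot\lambda+pX$. So $V(M)\subseteq\mathcal V_\lambda$ by Lemma 5.1.

By Lemma 2.1, extend $M$ to a $\tilde G$-module on which $\Omega$ is scalar. Choose a maximal weight $\eta$ of $M$, and let $\mu\in X$ be its restriction to $T$. Then $L(\mu)$ is a composition factor of $M$. Hence $\mu\in W\cdot\lambda+pX$ and $|\Phi_\mu|=|\Phi_\lambda|$.

Since $p$ is not special, (2.4) shows that $\alpha(x_\eta)=0$ exactly when $\alpha\in\Phi_\mu$. Therefore
$$\dim[\tilde{\mathfrak g},x_\eta]=|\Phi|-|\Phi_\lambda|=\dim\mathcal V_\lambda.$$
Proposition 4.1(a) and Corollary 3.3 give
$$\operatorname{As}(x_\eta)\subseteq V(M)\subseteq\mathcal V_\lambda,\qquad \dim\operatorname{As}(x_\eta)\ge\dim\mathcal V_\lambda.$$
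The set $\operatorname{As}(x_\eta)$ is closed and $\mathcal V_\lambda$ is irreducible. So both inclusions are equalities. ∎

**Remark 5.2.** The proof shows that $\mathcal V_\lambda=\operatorname{As}(x_{\tilde\lambda})$ for dominant $\lambda$ whenever $p$ is not special. So the support is the asymptotic cone of the semisimple orbit determined by $\lambda+\rho$. This description also holds at the bad primes that are not special, where the support need not be the closure of a Richardson orbit.

## 6. Proof of Theorem B

In this section $p$ is special. We use Bourbaki's numbering and coordinates.

**Proposition 6.1.** *If $\lambda$ is restricted and $\langle\lambda,\beta^\vee\rangle=0$ for all long simple roots $\beta$, then $V(L(\lambda))=\mathcal V_\lambda$.*

*Proof.* There is nothing to prove if $L(\lambda)=H^0(\lambda)$. This holds for $\lambda=0$ and in the following cases (see the tables of [Lü] for the last two):

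- type $B_n$, $p=2$, for the minuscule weight $\omega_n$;
- type $G_2$, $p=3$, for $\omega_1$ and $2\omega_1$, of dimensions $7$ and $27$;
- type $F_4$, $p=2$, for $\omega_4$ and $\omega_3+\omega_4$, of dimensions $26$ and $4096$.

It remains to treat type $C_n$, and the weight $\omega_3$ in type $F_4$. In both cases $p=2$. By Lemma 5.1 and Theorem 1.1, it suffices to prove $\dim V(L(\lambda))\ge|\Phi\smallsetminus\Phi_\lambda|$.

By Lemma 2.1, extend $L(\lambda)$ to $\tilde G$, with highest weight $\tilde\lambda$. Let $\beta$ be a long simple root. Put $x=x_{\tilde\lambda}$ and $y=x+e_\beta$. Proposition 4.1(b) and Corollary 3.3 give $\dim V(L(\lambda))\ge\dim[\tilde{\mathfrak g},y]$.

Let $\Sigma=\{\alpha\in\Phi:\alpha(x)=0\}$. By (2.4), it consists of all long roots together with the short roots in $\Phi_\lambda$. The nilpotent operator $\operatorname{ad}e_\beta$ commutes with $\operatorname{ad}x$. So $\operatorname{ad}y$ is bijective on the sum of the eigenspaces of $\operatorname{ad}x$ with nonzero eigenvalue. That sum has dimension $|\Phi\smallsetminus\Sigma|$.

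On the kernel of $\operatorname{ad}x$ we have $\operatorname{ad}y=\operatorname{ad}e_\beta$. The image there contains the following linearly independent vectors:

- the vector $e_\beta$, because $\beta$ belongs to a basis of $\tilde X$ by (2.1), and so is nonzero on $\mathfrak t$;
- the vector $\beta^\vee=[e_\beta,e_{-\beta}]$, which is nonzero because $\langle\tilde\rho,\beta^\vee\rangle=1$;
- the vector $e_{\beta+\gamma}$, for each $\gamma\in\Sigma$ with $\langle\gamma,\beta^\vee\rangle=-1$. Indeed, $\gamma-\beta$ is not a root because $\beta$ is long, so $[e_\beta,e_\gamma]=\pm e_{\beta+\gamma}$.

If $m$ is the number of such $\gamma$, then
$$\dim V(L(\lambda))\ge|\Phi\smallsetminus\Sigma|+2+m.\tag{6.1}$$

*Type $C_n$.* Write $\lambda+\rho=\sum\nu_i\varepsilon_i$, so that $\nu_n=1$. Suppose that $u$ of the $\nu_i$ are even and $v$ are odd.

The roots outside $\Sigma$ are the $\pm\varepsilon_i\pm\varepsilon_j$ with $\nu_i\not\equiv\nu_j\pmod 2$. There are $4uv$ of them. The long roots outside $\Phi_\lambda$ are the $\pm2\varepsilon_i$ with $\nu_i$ odd. So $|\Phi\smallsetminus\Phi_\lambda|=4uv+2v$.

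For $\beta=2\varepsilon_n$, the roots $\gamma$ are the $\pm\varepsilon_i-\varepsilon_n$ with $i<n$ and $\nu_i$ odd. Thus $m=2(v-1)$, and the right side of (6.1) is $4uv+2v$, as required.

*Type $F_4$, $\lambda=\omega_3$.* Here $\lambda+\rho=(7,3,2,1)$.

The short roots $\pm\varepsilon_i$ lie in $\Phi_\lambda$. The $16$ short roots $\frac12(\pm1,\pm1,\pm1,\pm1)$ do not, so $|\Phi\smallsetminus\Sigma|=16$. The long roots outside $\Phi_\lambda$ are the $12$ roots $\pm\varepsilon_3\pm\varepsilon_j$ with $j\ne3$. So $|\Phi\smallsetminus\Phi_\lambda|=28$.

For $\beta=\varepsilon_2-\varepsilon_3$, the roots $\gamma$ are
$$-\varepsilon_2,\qquad \varepsilon_3,\qquad -\varepsilon_2\pm\varepsilon_j,\qquad \varepsilon_3\pm\varepsilon_j\qquad(j=1,4).$$
Thus $m=10$, and the right side of (6.1) is $28$, as required. ∎

*Proof of Theorem B.* Steinberg's refined tensor product theorem [St, Theorem 11.1] gives
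$$L(\lambda)\cong L(\lambda_s)\otimes L(\lambda_l)\cong L(\lambda_s)\otimes\tau^*L'(\lambda'),$$
where $L'(\lambda')$ is the simple $G'$-module of highest weight $\lambda'$.

The support of a tensor product is the intersection of the supports [FP, SFB]. If $e^{[p]}=0$, then by definition $e\in V(\tau^*L'(\lambda'))$ if and only if $d\tau(e)\in V(L'(\lambda'))$. This includes the case $d\tau(e)=0$.

Long simple roots of $G$ correspond to short simple roots of $G'$. So Proposition 6.1 applies both to $(G,\lambda_s)$ and to $(G',\lambda')$, and the theorem follows. ∎

The exception in Theorem A is necessary. In type $B_2$ with $p=2$, the module $H^0(\omega_1)$ has dimension $5$, so its support contains every $e$ with $e^{[2]}=0$. But a long root vector acts on the four-dimensional module $L(\omega_1)$ with two Jordan blocks of size $2$. Hence $V(L(\omega_1))\ne\mathcal V_{\omega_1}$.

## 7. Two consequences

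**Corollary 7.1.** *Let $G=SL_n$, with $p$ arbitrary, and let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$. Let $\pi$ be the partition of $n$ formed by the multiplicities of the residues of $\lambda_1-1,\dots,\lambda_n-n$ modulo $p$. Let $e\ne0$ be an $n\times n$ matrix with $e^p=0$ and Jordan type $\sigma$. Then $e$ has a Jordan block of size less than $p$ on $L(\lambda)$ if and only if $\sigma\le\pi^{t}$ in the dominance order.*

*Proof.* The subsystem $\Phi_\lambda$ is conjugate to the root system of the Levi subgroup with block sizes $\pi$. The corresponding variety $G\cdot\mathfrak u_J$ is the closure of the nilpotent orbit of type $\pi^t$. Apply Theorem A. ∎

For $G=SL_n$ or $Sp_{2n}$, supports over the $r$th Frobenius kernel $G_r$ are varieties of commuting $r$-tuples of $p$-nilpotent elements of $\mathfrak g$.

**Corollary 7.2.** *Let $G=SL_n$ with $p>n^3/4$, or $G=Sp_{2n}$ with $p>n^3$. Write $\lambda=\sum_jp^j\lambda^{(j)}$ with each $\lambda^{(j)}$ restricted. The support variety of $L(\lambda)$ over $G_r$ is*
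$$\{(e_0,\dots,e_{r-1}) : [e_i,e_j]=0\text{ and }e_i\in\mathcal V_{\lambda^{(r-1-i)}}\text{ for all }i,j\}.$$

*Proof.* Under these bounds on $p$, Sobaje [So, Theorem 3.2] proves this formula with $V(L(\lambda^{(r-1-i)}))$ in place of $\mathcal V_{\lambda^{(r-1-i)}}$. Apply Theorem A. ∎
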